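# Invariant regions for the compressible Navier–Stokes equations and the isothermal inviscid limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a maximum principle for the one-dimensional barotropic Navier–Stokes equations with constant viscosity. It holds for the Riemann invariants of the Euler equations once the velocity is replaced by an explicit average over the past of each fluid particle. For every law $p=c\rho^\gamma$ with $\gamma>1$, and for a class of general laws, this gives $L^\infty$ bounds for large data that are independent of the viscosity and of time. The inviscid limit is therefore bounded, and it stays in the invariant region of its data. For the isothermal law $p=\rho$ the same construction produces signed entropy dissipation. We deduce the vanishing physical viscosity limit for $\gamma=1$, for large data that may contain vacuum.

## 1. Introduction

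We consider
$$\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p(\rho))_x=\varepsilon u_{xx},\qquad x\in\mathbb R,\ t>0. \tag{1}$$
For $\varepsilon=0$ these are the Euler equations. Define $r(\rho)$ and the enthalpy $H(\rho)$ by
$$r'=\sqrt{p'}/\rho,\qquad H'=p'/\rho .$$

### 1.1 Previous results

With *artificial* viscosity the regions $\{r(\rho)\pm u\le w^\pm\}$ are invariant [CCS]. The theory of bounded entropy solutions rests on this fact. That theory is due to DiPerna [Di], Ding, Chen and Luo [DCL, Ch], and Lions, Perthame, Tadmor and Souganidis [LPT, LPS] for $\gamma>1$. Chen and LeFloch [CL1, CL2] treated general laws, and Huang and Wang [HW] treated $\gamma=1$ (see also [LS]).

For (1) these regions are not invariant, and the classical pointwise bounds [Ka, KS, Ho] depend on $\varepsilon$. Chen and Perepelitsa [CP] singled out two obstacles: there is no natural invariant region controlling the sup norm, and convex entropies need not produce signed dissipation. They bypassed both and proved convergence to a *finite-energy* Euler solution for $p=c\rho^\gamma$, $\gamma>1$. Schrecker and Schulz [SS1, SS2] extended this to laws that are polytropic near vacuum and isothermal at high density. Chen, Huang, Li, Wang and Wang [CHLWW] developed the framework for further general laws. Other methods treat small $BV$ data [CKV] and isothermal Riemann shocks [EEKO].

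To my knowledge, two basic questions about large data have remained open.

1. Are the solutions of (1) bounded uniformly in $\varepsilon$? The finite-energy theory gives integral bounds such as $\rho p+\rho|u|^3\in L^1_{loc}$. It does not show that the limit is bounded, even for smooth bounded data.
2. Does the inviscid limit hold for $p=\rho$? The finite-energy theory requires an exponent $\gamma>1$ at the vacuum.

We answer both questions affirmatively.

### 1.2 Invariant regions

Let $p\in C^\infty(0,\infty)$, with $p'>0$ and $p(0+)=0$. We assume that, for some $\gamma_0\ge1$,
$$\gamma_0\le\gamma(\rho):=1+\frac{\rho p''(\rho)}{p'(\rho)}\le\gamma_0+1\qquad(\rho>0). \tag{2}$$
This covers every power law with $\gamma\ge1$, positive combinations of powers with exponents in $[\gamma_0,\gamma_0+1]$, and the white dwarf law. Both $r$ and $H$ increase to $+\infty$. We take $r(0)=H(0)=0$ if $\gamma_0>1$, and $r=H=\log\rho$ if $p=\rho$. Otherwise any primitives will do.

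A solution on $[0,T]\times\mathbb R$ is *regular* if it is smooth and $\log\rho$, $u$ and all their derivatives are bounded. The bounds may depend on $\varepsilon$ and $T$. Smooth data with positive density that are constant near $\pm\infty$ have global regular solutions [Ka, KS, Ho].

Let $h=u+\varepsilon\rho_x/\rho^2$ be the effective velocity of [Ka, BD], with initial value $h_0$. Define $\rho^\sharp\ge\rho_0$ and $w^\pm$ by
$$H(\rho^\sharp)=H(\rho_0)+\varepsilon\frac{(\partial_xh_0)_+}{\rho_0},\qquad w^\pm=\sup_x\big(r(\rho^\sharp)\pm h_0\big). \tag{3}$$
Give each fluid particle its own clock
$$s=\frac1\varepsilon\int_0^t\rho\,p'(\rho)\,dt',$$
the integral being taken along its path. Regard the velocity of the particle as a function of $s$, and set
$$v(s)=\int_0^sK(\sigma)u(s-\sigma)\,d\sigma+\bar K(s)h_0,\qquad K(\sigma)=\frac{e^{-\sigma}}{\sqrt{\pi\sigma}},\quad \bar K(s)=\int_s^\infty K. \tag{4}$$
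Here $h_0$ is evaluated at the initial position of the particle. Note that $\int_0^\infty K=1$.

**Theorem 1.** *Assume (2). Let $\varepsilon>0$, and let $(\rho,u)$ be a regular solution of (1) on $[0,T]\times\mathbb R$.*

*(a) At every point,*
$$r(\rho)+v\le w^+,\qquad r(\rho)-v\le w^-.$$
*In particular $\rho\le\rho_*$, where $r(\rho_*)=\frac12(w^++w^-)$.*

*(b) If $\gamma_0>1$, then*
$$|u|\le\|u_0\|_\infty+\frac{9\gamma_0}{\min(1,\gamma_0-1)}\max(w^+,w^-).$$

No smallness, decay or finite energy is assumed. For fixed regular data, $w^\pm$ are bounded for $\varepsilon\le1$, so the bounds are uniform in $\varepsilon$ and in time. As $\varepsilon\to0$, $w^\pm$ tend to the Euler values $\sup(r(\rho_0)\pm u_0)$.

### 1.3 The inviscid limit

We consider two cases.

- **(I)** $p=\rho$.
- **(II)** Either $p=c\rho^\gamma$ with $\gamma>1$, or $p$ satisfies (2) with $\gamma_0>1$ together with the Chen–LeFloch condition. The latter says that near vacuum $p=c\rho^{\gamma_1}(1+\varpi(\rho))$, with $1<\gamma_1<3$ and $|\varpi^{(n)}|\le C\rho^{\gamma_1-1-n}$ for $0\le n\le4$.

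Write $j=\rho u$. Fix $\bar w^\pm$ such that the compact set
$$\Sigma=\text{closure of }\{(\rho,\rho u):\ \rho>0,\ r(\rho)\pm u\le\bar w^\pm\}$$
is nonempty. Let $(\rho_0,j_0):\mathbb R\to\Sigma$ be any measurable function. All data with bounded density and velocity are of this form.

As in [CP, SS1], we regularize the data. Call smooth data $(\rho_0^\varepsilon,u_0^\varepsilon)$ *well prepared* if $(\rho_0^\varepsilon,\rho_0^\varepsilon u_0^\varepsilon)\to(\rho_0,j_0)$ in $L^1_{loc}$ and
$$\limsup_{\varepsilon\to0}\,\sup_x\big(r(\rho_0^\varepsilon)\pm u_0^\varepsilon\big)\le\bar w^\pm,\qquad
\varepsilon\sup_x\Big(\frac{1+|\partial_xu_0^\varepsilon|+|\partial_xh_0^\varepsilon|}{\rho_0^\varepsilon}+\frac{|\partial_x\rho_0^\varepsilon|}{(\rho_0^\varepsilon)^2}\Big)\to0. \tag{5}$$

Such data always exist. On $\{\rho_0<1/n\}\cup\{|x|>n\}$, replace the data by a state of $\Sigma$ with density $1/n$. Mollify the functions $r$ and $u$ at a sufficiently small scale; this preserves the constraints. Then let $n\to\infty$ slowly enough as $\varepsilon\to0$. These data are constant near $\pm\infty$, so they have global regular solutions.

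**Theorem 2.** *In case (I) or (II), let $(\rho^\varepsilon,u^\varepsilon)$ be global regular solutions with well prepared data. Along a subsequence,*
$$(\rho^\varepsilon,\rho^\varepsilon u^\varepsilon)\to(\rho,j)\quad\text{in }L^m_{loc}([0,\infty)\times\mathbb R)\text{ for every }m<\infty.$$
*The limit takes values in $\Sigma$. It is a weak solution of the Euler equations with data $(\rho_0,j_0)$, and it satisfies the local energy inequality.*

*In case (I) it also satisfies $\partial_t\eta_\xi+\partial_xq_\xi\le0$, including the initial data, for all the convex weak entropy pairs of Huang and Wang:*
$$\eta_\xi=\rho^{\frac1{1-\xi^2}}\exp\Big(\frac{\xi}{1-\xi^2}\frac j\rho\Big),\qquad q_\xi=\Big(\frac j\rho+\xi\Big)\eta_\xi,\qquad|\xi|<1 .$$

We do not claim uniqueness of the limit. In case (II) we do not claim the entropy inequality for every convex weak entropy.

### 1.4 The idea

Let $y$ be the mass coordinate, and put $D=\partial_s$, $R=\log\rho$, $\theta=\sqrt{p'}$ and $\varepsilon=1$. Linearized at a constant state, (1) reads
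$$R_y=-D(1+D)^{-1}u,\qquad u_y=-\theta^2DR.$$
With $v=(1+D)^{-1/2}u$ and $L=D(1+D)^{-1/2}$, this becomes diagonal:
$$(\partial_y\pm\theta L)(\theta R\pm v)=0 .$$
The operator $L$ is a fractional time derivative of Marchaud type, and it obeys a maximum principle.

In the nonlinear problem, neighbouring particles have different clocks. This creates a commutator $Q$. The main point is that $Q$ is positive, and large enough to absorb the error caused by the variation of $\theta$.

## 2. Two identities

In Sections 2–5 we take $\varepsilon=1$, by rescaling $t$ and $x$. We use the mass coordinate, $dy=\rho\,dx-\rho u\,dt$, in which (1) becomes
$$R_t=-\rho u_y,\qquad u_t=(\rho u_y-p)_y. \tag{6}$$
Put $\lambda=\rho p'(\rho)$, $D=\partial_s=\lambda^{-1}\partial_t$ and $f=u-h$. Then $h=u+R_y$ and $h_t=-p_y=\lambda f$. Since $d\lambda/dp=\gamma(\rho)$, we obtain
$$Dh=f=-R_y,\qquad DH=-u_y,\qquad \lambda_y=-\gamma(\rho)h_t. \tag{7}$$

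Extend the history of each particle to $s<0$ by
$$u=h=v=h_0,\qquad f=0,\qquad\rho=\rho^\sharp .$$
Let $\nu=-K'=(1+\frac1{2\sigma})K$. Note that $\bar K\le K\le\nu$. Define
$$M\phi(s)=\int_0^\infty K(\sigma)\phi(s-\sigma)\,d\sigma,\qquad L\phi(s)=\int_0^\infty\big(\phi(s)-\phi(s-\sigma)\big)\nu(\sigma)\,d\sigma .$$
Thus $v=Mu$. Suppose $\phi$ is constant for $s<0$ and $C^1$ for $s>0$, with $D\phi$ integrable near $0+$. Integration by parts gives, for $s>0$,
$$L\phi=DM\phi=\int_0^sK(\sigma)D\phi(s-\sigma)\,d\sigma+K(s)\big(\phi(0+)-\phi(0-)\big). \tag{8}$$
Taking $\phi=u$ shows that $v$ also has this regularity.

At a fixed point $(t,y)$ with $t>0$, write $F(\sigma)=f(s-\sigma)$ and $\tilde\gamma(\sigma)=\gamma(\rho(s-\sigma))$. Set
$$G(\sigma)=\int_0^\sigma\tilde\gamma F,\qquad Q=\int_0^\infty K\Big(\tilde\gamma F^2-\frac{GF}{2\sigma}\Big)d\sigma. \tag{9}$$

**Proposition 3.** *For $t>0$,*
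$$R_y=-Lv,\qquad v_y=-LH-Q-J, \tag{10}$$
*where $J=K(s)(\partial_yh_0)_+-\bar K(s)\,\partial_yh_0\ge0$.*

*Proof.* We have $K*K=e^{-\sigma}$ and $(1+D)h=u$. Hence $h=M^2u=Mv$, and $Lv=Dh=-R_y$.

For the second identity, integrate (4) by parts:
$$v(t,y)=u(t,y)-\bar K(s)(u_0-h_0)-\int_0^t\bar K(\sigma)\,u_t(t',y)\,dt',\qquad\sigma=s(t,y)-s(t',y).$$
By (7),
$$\sigma_y=\int_{t'}^t\lambda_y\,dt''=-G(\sigma).$$
So $\partial_y\bar K(\sigma)=K(\sigma)G(\sigma)$. This is bounded, and we may differentiate under the integral.

The terms in which $\partial_y$ falls on $u$ or on the data sum to
$$\int_0^sK(\sigma)u_y(s-\sigma)\,d\sigma+\bar K(s)\partial_yh_0=-LH-J.$$
Here we used $u_y=-DH$, formula (8), and $H(0-)-H(0+)=(\partial_yh_0)_+$.

Next, $u_0-h_0=F(s-)$ and $(Du)(s-\sigma)=F-F'$. The terms in which $\partial_y$ falls on $\bar K$ therefore sum to
$$-K(s)G(s)F(s-)-\int_0^sKG\,(F-F')\,d\sigma=-\int_0^s\big(KG+(KG)'\big)F\,d\sigma .$$
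Since $K+K'=-K/(2\sigma)$ and $G'=\tilde\gamma F$, this equals $-Q$. ∎

## 3. Positivity of the commutator

**Lemma 4.** *Let $F$ be bounded and measurable, with compact support in $[0,\infty)$. Let $\tilde\gamma$ be measurable with values in $[\gamma_0,2\gamma_0]$, and define $Q$ by (9). Put*
$$V(\sigma)=\int_0^\infty K(\tau)\Big(F(\sigma+\tau)+\int_{\sigma+\tau}^\infty F\Big)d\tau,\qquad\Gamma=\int_0^\infty\big(V(0)-V(\sigma)\big)^2\nu(\sigma)\,d\sigma .$$
*Then $Q\ge\frac{\gamma_0}4\Gamma$.*

In Section 2 we have $v(s-\sigma)=h_0+V(\sigma)$, and (2) gives $\gamma_0\le\tilde\gamma\le2\gamma_0$. So the lemma yields
$$Q\ge\frac{\gamma_0}4\int_0^\infty\big(v(s)-v(s-\sigma)\big)^2\nu(\sigma)\,d\sigma. \tag{11}$$

*Proof.* Norms and inner products are those of $L^2((0,\infty),K\,d\sigma)$. Let $P=\|F\|^2$, and let $Q_0$ be the value of (9) for $\tilde\gamma\equiv1$. It suffices to prove
$$Q\ge\gamma_0\Big(\frac56Q_0+\frac1{24}P\Big) \tag{12}$$
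and
$$\frac{10}3Q_0+\frac16P\ge\Gamma. \tag{13}$$

**Step 1: proof of (12).** Let $A\phi(\sigma)=\frac1{2\sigma}\int_0^\sigma\phi$. For $\phi\in C_c(0,\infty)$ and $g=\int_0^\sigma\phi$,
$$\langle A\phi,\phi\rangle=-\frac14\int\Big(\frac K\sigma\Big)'g^2\,d\sigma\ge\frac38\int\frac{Kg^2}{\sigma^2}\,d\sigma=\frac32\|A\phi\|^2 .$$
Hence $\|\phi-3A\phi\|\le\|\phi\|$. By density $I-3A$ is a contraction, and so is $I-3A^*$.

Put $Z=F-A^*F$. Then $Q=\langle\tilde\gamma F,Z\rangle$ and $Q_0=\langle F,Z\rangle$. Also $3Z-2F=(I-3A^*)F$. Expanding $\|3Z-2F\|^2\le P$ gives
$$\|Z\|^2\le\tfrac13(4Q_0-P).$$
We have pointwise
$$\tilde\gamma FZ\ge\gamma_0\big(FZ-\tfrac18(F-2Z)^2\big).$$
This is clear where $FZ\ge0$. Where $FZ<0$, it follows from $(F-2Z)^2\ge-8FZ$ and $\tilde\gamma\le2\gamma_0$. Integrating,
$$Q/\gamma_0\ge\tfrac32Q_0-\tfrac18P-\tfrac12\|Z\|^2\ge\tfrac56Q_0+\tfrac1{24}P .$$

**Step 2: reduction of (13) to a kernel.** Regard $e^\sigma F$ as a bounded function of $e^{-\sigma}\in(0,1]$, and approximate it boundedly and almost everywhere by polynomials. This gives finite sums of decaying exponentials $F_n\to F$ a.e., with $|F_n|\le Ce^{-\sigma}$. By dominated convergence, the corresponding values of $P$, $Q_0$ and $V(\sigma)$ converge. By Fatou's lemma, it is enough to prove (13) for
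$$F=\sum_ic_ia_ie^{-a_i\sigma},\qquad a_i>0,\ c_i\in\mathbb R .$$

For $a,b>0$ put
$$\alpha=\sqrt{1+a},\quad\beta=\sqrt{1+b},\quad\kappa=\sqrt{1+a+b},\quad\Delta=(\kappa+\alpha)(\kappa+\beta).$$
We use the elementary integrals
$$\int Ke^{-a\sigma}=\frac1\alpha,\qquad\int(1-e^{-a\sigma})\,\nu=\frac a\alpha,\qquad\int K\,\frac{e^{-b\sigma}-e^{-(a+b)\sigma}}{2\sigma}=\kappa-\beta .$$
If $F=ae^{-a\sigma}$, then $V=\alpha e^{-a\sigma}$. Evaluate the symmetric bilinear forms of $P$, $Q_0$ and $\Gamma$ on the pair $ae^{-a\sigma}$, $be^{-b\sigma}$. Using $\kappa^2-\alpha^2=b$ and $\kappa^2-\beta^2=a$, we find
$$P(a,b)=\frac{ab}\kappa,$$
$$Q_0(a,b)=\frac{ab}\kappa-\frac{a(\kappa-\alpha)+b(\kappa-\beta)}2=\frac{ab}{2\kappa}\Big(\frac\alpha{\kappa+\alpha}+\frac\beta{\kappa+\beta}\Big),$$
$$\Gamma(a,b)=\alpha\beta\Big(\frac a\alpha+\frac b\beta-\frac{a+b}\kappa\Big)=\frac{ab}\kappa\Big(\frac\beta{\kappa+\alpha}+\frac\alpha{\kappa+\beta}\Big).$$
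Since $\alpha^2+\beta^2=\kappa^2+1$, it follows that
$$\Big(\frac{10}3Q_0+\frac16P-\Gamma\Big)(a,b)=\frac{ab}\Delta\left[\frac56(\alpha+\beta-\kappa)+\frac{\frac72\alpha\beta-1}\kappa\right]. \tag{14}$$
We must show that this kernel is positive semidefinite; we say *positive* for short. Sums, products and pointwise limits of positive kernels are positive.

**Step 3: the elementary factors.** The kernels $1$, $ab$, $\alpha\beta$ and $1/\kappa=\int Ke^{-a\sigma}e^{-b\sigma}$ are positive. For $z>0$, so is
$$e^{-z\kappa}=\int_0^\infty\frac{z\,e^{-\sigma-z^2/4\sigma}}{2\sqrt\pi\,\sigma^{3/2}}\,e^{-a\sigma}e^{-b\sigma}\,d\sigma .$$
Therefore
$$\Theta:=\frac1{\alpha+\beta+\kappa}=\int_0^\infty e^{-z\alpha}e^{-z\beta}e^{-z\kappa}\,dz$$
is positive. From $(\alpha+\beta)^2-\kappa^2=1+2\alpha\beta$ and $(\alpha+\beta+\kappa)^2=2\Delta+1$ we get
$$\alpha+\beta-\kappa=(1+2\alpha\beta)\Theta,\qquad\frac1\Delta=2\sum_{n\ge1}\Theta^{2n}.$$
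Both kernels are positive. Since $\frac72>\pi$, it remains to show that $(\pi\alpha\beta-1)/\kappa$ is positive.

**Step 4: the last factor.** Let $N\phi(\sigma)=\int_0^\infty K(\tau)\phi(\sigma+\tau)\,d\tau$. Since $\int Ke^{\tau/2}\,d\tau=\sqrt2$, the Cauchy–Schwarz inequality gives
$$\|N\phi\|^2\le\sqrt2\int_0^\infty\phi(z)^2\int_0^zK(z-\tau)K(\tau)e^{-\tau/2}\,d\tau\,dz .$$
Substitute $\tau=z\sin^2\vartheta$ and use $\sin\vartheta\ge2\vartheta/\pi$. The inner integral is
$$\frac2\pi e^{-z}\int_0^{\pi/2}e^{-\frac z2\sin^2\vartheta}\,d\vartheta\le e^{-z}\sqrt{\frac\pi{2z}}=\frac\pi{\sqrt2}K(z).$$
Hence $\|N\phi\|^2\le\pi\|\phi\|^2$. Take $\phi=\sum c_i\sqrt{1+a_i}\,e^{-a_i\sigma}$, so that $N\phi=\sum c_ie^{-a_i\sigma}$. The inequality then says exactly that $(\pi\alpha\beta-1)/\kappa$ is positive. ∎

## 4. Proof of Theorem 1(a)

Write $H=\mathsf H(r)$. The function $\mathsf H$ is defined on $(r(0+),\infty)$, and by (2),
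$$\mathsf H'=\theta=\sqrt{p'},\qquad0\le\mathsf H''=\frac{\gamma(\rho)-1}2\le\frac{\gamma_0}2. \tag{15}$$
Let $\theta_0=\inf\sqrt{p'(\rho_0)}>0$, and let $\bar s<\infty$ be the supremum of $s$ on $[0,T]\times\mathbb R$.

The function $W=r+v$ is bounded and continuous on this strip, and $C^1$ in $y$ for $t>0$. It satisfies $W\le w^+$ at $t=0$, and also on the extended history $s<0$.

Suppose that $\sup W=w^++2c_0$ with $c_0>0$. For small $\delta>0$, the function $W-\delta\sqrt{1+y^2}$ attains its maximum at a point where
$$t>0,\qquad W\ge w^++c_0,\qquad|W_y|\le\delta .$$
Along the particle through this point,
$$W(s-\sigma)\le W(s)-c_0\mathbf 1_{\sigma>s}.$$
With $d(\sigma)=v(s)-v(s-\sigma)$, this reads
$$r(s-\sigma)\le r(s)+d(\sigma)-c_0\mathbf 1_{\sigma>s}.$$
By (15), and since $\rho^\sharp\ge\rho_0$,
$$H(s-\sigma)\le\mathsf H\big(r(s)+d\big)-\theta_0c_0\mathbf 1_{\sigma>s}\le H(s)+\theta(s)\,d+\frac{\gamma_0}4d^2-\theta_0c_0\mathbf 1_{\sigma>s}.$$
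Subtract $H(s)$, integrate against $\nu$, and use (11):
$$-LH\le\theta Lv+Q-\theta_0c_0K(s).$$
By (10), $r_y=\theta R_y=-\theta Lv$ and $v_y\le-LH-Q$. Therefore
$$W_y\le-\theta_0c_0K(\bar s).$$
The right side is negative and independent of $\delta$. This contradicts $|W_y|\le\delta$ for small $\delta$. Hence $r+v\le w^+$.

The reflection $(x,u)\mapsto(-x,-u)$ preserves (1) and the definition of $\rho^\sharp$, and it reverses the signs of $h$ and $v$. It gives $r-v\le w^-$. ∎

## 5. The velocity bound

Since $h=Mv$, a bound on $v$ is also a bound on $h$. The next lemma passes from $h$ to $u$. Its statement is invariant under the rescaling that removed $\varepsilon$.

**Lemma 5.** *Assume (2). Suppose that a regular solution satisfies, for some $B,\rho_*>0$ and $\delta\in(0,1]$,*
$$|h|\le B,\qquad\rho\le\rho_*,\qquad p'(\rho)\le B^2(\rho/\rho_*)^\delta\qquad\text{on }[0,T]\times\mathbb R .$$
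*Then $|u|\le\|u_0\|_\infty+9B/\delta$.*

*Proof.* By (6) there is a potential $\varphi$ with $\varphi_y=u$ and $\varphi_t=\rho u_y-p$. As in [KS], the function $\psi=\varphi+\log(\rho/\rho_*)$ satisfies $\psi_y=h$ and $\psi_t=-p\le0$.

Let $\tilde\psi$ be the average of $\psi$ over $[y-1/B,\,y+1/B]$, and put $\tilde h=\tilde\psi_y$. Then
$$|\tilde\psi-\psi|\le1,\qquad|\tilde h|\le B,\qquad|\tilde\psi_{yy}|\le B^2,\qquad\tilde\psi_t\le0 .$$
Put $\omega=\tilde\psi-\varphi$ and $E=e^{\delta\omega}$. Then $0<E\le e$ and $p'\le eB^2E$.

Consider the operator $\mathcal P=\partial_t-\rho\,\partial_y^2-\rho(h-u)\partial_y$. From (6) and $R_y=h-u$ we get
$$\mathcal Pu=\rho p'(u-h).$$
Since $p$ is convex, $p\le\rho p'\le\rho B^2$. Hence
$$\mathcal P\omega=\tilde\psi_t+p-\rho\tilde\psi_{yy}-\rho(u-h)(u-\tilde h)\le\rho\big(2B^2-(u-h)(u-\tilde h)\big).$$
Also $\mathcal PE\le\delta E\,\mathcal P\omega$.

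Where $u\ge6B/\delta$, both $u-h$ and $u-\tilde h$ are at least $5B/\delta$. At such points,
$$\mathcal P(u+BE)\le\rho E\big[(e-5)B^2(u-h)+2\delta B^3\big]<0 .$$
In particular this holds wherever
$$u+BE>\max(\|u_0\|_\infty,6B/\delta)+eB.$$
That set does not meet $t=0$. The function $u+BE$ and the coefficients of $\mathcal P$ are bounded, so the parabolic maximum principle on the line shows that the set is empty. This bounds $u$ from above. Reflection bounds it from below. ∎

**Proof of Theorem 1(b).** Let $w=\max(w^+,w^-)$. Since $r\ge0$, part (a) gives $|v|\le w$, and hence $|h|\le w$. By (15),
$$\sqrt{p'(\rho_*)}\le\tfrac{\gamma_0}2r(\rho_*)\le\gamma_0w.$$
By (2), $p'(\rho)\le p'(\rho_*)(\rho/\rho_*)^{\gamma_0-1}$ for $\rho\le\rho_*$. Apply Lemma 5 with $B=\gamma_0w$ and $\delta=\min(1,\gamma_0-1)$. ∎

## 6. Proof of Theorem 2

We restore $\varepsilon$ but usually omit it as a superscript. Constants $C$ are independent of small $\varepsilon$.

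### 6.1 Quoted results

**Murat's lemma** [Mu]. Let a sequence be bounded in $W^{-1,\infty}_{loc}$. Suppose it is the sum of a sequence precompact in $H^{-1}_{loc}$ and a sequence bounded in $L^1_{loc}$. Then it is precompact in $H^{-1}_{loc}$.

**Compactness in case (I)** ([HW]; see also [CHW, Theorem 2.2]). Let $0\le\rho^\varepsilon\le C$ and $|j^\varepsilon|\le\rho^\varepsilon(C+|\log\rho^\varepsilon|)$. Suppose that $\partial_t\eta_\xi(\rho^\varepsilon,j^\varepsilon)+\partial_xq_\xi(\rho^\varepsilon,j^\varepsilon)$ is precompact in $H^{-1}_{loc}$ for every $|\xi|<1$. Then a subsequence of $(\rho^\varepsilon,j^\varepsilon)$ converges in $L^m_{loc}$ for all $m<\infty$.

**Compactness in case (II)** [Di, DCL, Ch, LPT, LPS, CL1, CL2]. The same conclusion holds if $0\le\rho^\varepsilon\le C$, $|j^\varepsilon|\le C\rho^\varepsilon$, and $\partial_t\eta+\partial_xq$ is precompact in $H^{-1}_{loc}$ for every weak entropy pair generated from the entropy kernel by a $C^2_c$ function.

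**Entropy bounds in case (II)** ([CP, Lemma 2.1], [SS1, Lemma 3.8]). For these pairs, regard $\eta_j$ as a function of $(\rho,u)$. On bounded sets of $(\rho,u)$,
$$|\eta|+|q|+|\eta_j|+|\partial_u\eta_j|\le C,\qquad|\partial_\rho\eta_j|\le C\sqrt{p'}/\rho. \tag{16}$$

### 6.2 Estimates common to both cases

In both cases $r$ is a uniformly continuous function of $H$. So (3) and (5) show that the constants in Theorem 1 satisfy $w^\pm\le\bar w^\pm+o(1)$. Hence
$$r(\rho)\pm v\le\bar w^\pm+o(1),\qquad\rho\le C. \tag{17}$$
This holds uniformly in space and time, including on the extended history.

**Lemma 6.** *Suppose $|u|,|h|\le\Lambda$ on $[0,T]\times\mathbb R$, where $\Lambda\ge1$. Then for each $X>0$,*
$$\int_0^T\!\!\int_{-X}^X\Big(\varepsilon u_x^2+\varepsilon\frac{p'}{\rho^2}\rho_x^2+\frac{\rho^2p'}\varepsilon(u-v)^2\Big)dx\,dt\le C_{T,X}\,\Lambda^3 .$$

*Proof.* Put $\Pi=\rho H-p$. Both $\Pi$ and $\rho H$ are bounded, by (17). The energy identities for $u$ and $h$ are
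$$\partial_t\big(\tfrac12\rho u^2+\Pi\big)+\partial_x\big(\tfrac12\rho u^3+\rho Hu\big)=\tfrac\varepsilon2(u^2)_{xx}-\varepsilon u_x^2, \tag{18}$$
$$\partial_t\big(\tfrac12\rho h^2+\Pi\big)+\partial_x\big(\tfrac12\rho uh^2+\rho Hu\big)=-\varepsilon\frac{p'}{\rho^2}\rho_x^2=-\frac{\rho^2p'}\varepsilon f^2 .$$
Test them with a cutoff equal to $1$ on $I=[-X-\Lambda T,\,X+\Lambda T]$. This bounds both dissipations on $[0,T]\times I$ by $C\Lambda^3$.

Since $v=Mh+Mf$ and $Dh=f$,
$$v-h=\int_0^s(K-\bar K)(\sigma)f(s-\sigma)\,d\sigma,\qquad0\le K-\bar K\le K .$$
Young's inequality gives $\int(u-v)^2\,ds\le4\int f^2\,ds$ along each particle. A particle that meets $[-X,X]$ during $[0,T]$ stays in $I$ during $[0,T]$. Integrate over these particles, using $ds\,dy=\varepsilon^{-1}\rho^2p'\,dx\,dt$. ∎

### 6.3 Case (II)

By Theorem 1, $\rho$, $u$, $v$ and $h$ are uniformly bounded. For a weak entropy pair evaluated at $(\rho,\rho u)$,
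$$\partial_t\eta+\partial_xq=\varepsilon(\eta_ju_x)_x-\varepsilon(\partial_u\eta_j)u_x^2-\varepsilon(\partial_\rho\eta_j)\rho_xu_x .$$
By (16) and Lemma 6, the first term on the right tends to zero in $H^{-1}_{loc}$, and the others are bounded in $L^1_{loc}$. Murat's lemma and the compactness theorem give strong convergence along a subsequence.

The uniform bounds let us pass to the limit in (1) and in (18), where we discard $-\varepsilon u_x^2\le0$. They also show, with Lemma 6, that $\rho(u-v)\to0$ locally in measure. By (17), the limit takes values in $\Sigma$.

### 6.4 Case (I)

Fix $T$, and put $\ell=\log(1/\varepsilon)$.

**Step 1: logarithmic bounds.** We use the maximum principle for the total stress (compare [CDNP]). In mass coordinates, $\tau=1-\varepsilon u_y$ solves
$$\tau_t=\varepsilon(\rho\tau)_{yy}.$$
By (5), $\tau\ge0$ initially, hence for all times. Thus $(1/\rho)_t=u_y\le1/\varepsilon$. Since $\rho_0^\varepsilon\ge\varepsilon$,
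$$\rho\ge\frac\varepsilon{1+T}. \tag{19}$$
By (17), $|v|\le C\ell$, and so $|h|\le C\ell$. Lemma 5, with $B=C\ell$ and $\delta=1/\ell$, gives $|u|\le C\ell^2$. Lemma 6 then gives
$$\|\rho(u-v)\|_{L^2([0,T]\times[-X,X])}\le C\varepsilon^{1/2}\ell^3. \tag{20}$$

**Step 2: signed entropy dissipation.** Fix $|\xi|<1$, and put
$$k=\frac\xi{1-\xi^2},\qquad b=\frac{\xi^2}{1-\xi^2},\qquad n=|k|-b=\frac{|\xi|}{1+|\xi|}<\frac12 .$$
Let $S=e^{kv+bR}$. Evaluate the entropy pair at $(\rho,\rho v)$, so that $\eta_\xi=\rho S$ and $q_\xi=(v+\xi)\rho S$. By (17) and (19), on the whole history up to time $T$,
$$S\le C\rho^{-n}\le C\varepsilon^{-n}. \tag{21}$$
Together with (17), the first inequality shows that $\eta_\xi$ and $q_\xi$ are uniformly bounded.

Here $H=R$ and $\lambda=\rho$, so (10) reads
$$\varepsilon R_y=-Lv,\qquad\varepsilon v_y=-LR-Q-J,$$
with $Q,J\ge0$. Since $\xi(1+b)=k$ and $\xi k=b$,
$$\varepsilon\,\partial_y(\xi\rho S)=\varepsilon\rho S\,(kR_y+bv_y)=-\rho S\,L(\log S)-b\rho S(Q+J).$$
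By (8), $\varepsilon\,\partial_t(MS)=\rho\,LS$. Adding the two identities,
$$\partial_t(MS)+\partial_y(\xi\rho S)=-\frac\rho\varepsilon\big(\mathcal B+bS(Q+J)\big),\qquad\mathcal B=S\,L(\log S)-LS .$$
The term $\mathcal B$ is a convexity defect of the kind used in [CC]. From $z-1-\log z\ge(\sqrt z-1)^2$ we get
$$\mathcal B\ge\int_0^\infty\Big(\sqrt{S(s-\sigma)}-\sqrt{S(s)}\Big)^2\nu(\sigma)\,d\sigma. \tag{22}$$
In Eulerian coordinates the identity becomes
$$\partial_t(\rho\,MS)+\partial_x(\rho u\,MS+\xi\rho S)=-\mu,\qquad\mu\ge\frac{\rho^2}\varepsilon\mathcal B\ge0. \tag{23}$$
For fixed $\varepsilon$ we have $\mu=O(t^{-1/2})$, so (23) holds weakly up to $t=0$. By (5), the initial value of $\rho\,MS$ is
$$\rho_0^\varepsilon(\rho^\sharp)^be^{kh_0^\varepsilon}=(1+o(1))\,\eta_\xi(\rho_0^\varepsilon,\rho_0^\varepsilon u_0^\varepsilon).$$

**Step 3: removing the average.** Let $Y=MS-S$. Jensen's inequality, (21), (22) and $K\le\nu$ give $Y^2\le C\varepsilon^{-n}\mathcal B$. Hence
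$$(\rho Y)^2\le C\varepsilon^{1-n}\mu. \tag{24}$$
The flux in (23) equals $q_\xi+\rho uY+\rho(u-v)S$.

Multiply (23) by $\zeta(x)^2$, where $\zeta\in C_c^\infty(\mathbb R)$, and integrate over $[0,T]\times\mathbb R$. Drop the nonnegative term at time $T$. By (20), (21) and (24), the quantity $\mathcal D=\iint\zeta^2\mu$ satisfies
$$\mathcal D\le C+C\ell^2\big(\varepsilon^{1-n}\mathcal D\big)^{1/2}+C\varepsilon^{1/2-n}\ell^3 .$$
Since $n<\frac12$, we conclude that $\mathcal D\le C$. So $\mu$ is bounded in $L^1_{loc}$. It follows that $\rho Y$, $\rho uY$ and $\rho(u-v)S$ all tend to zero in $L^2([0,T]\times[-X,X])$.

Now rewrite (23) as
$$\partial_t\eta_\xi+\partial_xq_\xi=-\mu-\partial_t(\rho Y)-\partial_x\big(\rho uY+\rho(u-v)S\big). \tag{25}$$
By Murat's lemma, the left side is precompact in $H^{-1}_{loc}$.

**Step 4: passage to the limit.** By (17) and Step 3, the Huang–Wang theorem applies to $(\rho^\varepsilon,\rho^\varepsilon v^\varepsilon)$. A subsequence converges in every $L^m_{loc}$ to a pair $(\rho,j)$, which takes values in $\Sigma$ by (17).

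The quantities $|u|$, $|v|$ and $|\log\rho|$ are at most $C\ell^2$. By (20) and interpolation, the differences
$$\rho(u-v),\qquad\rho(u^2-v^2),\qquad\rho(u^3-v^3),\qquad\rho(u-v)\log\rho$$
tend to zero in every $L^m_{loc}$ with $m<\infty$. In particular $\rho^\varepsilon u^\varepsilon\to j$. Moreover, $\varepsilon u$ and $\varepsilon u^2$ tend to zero uniformly.

The functions $j^2/\rho$, $j^3/\rho^2$, $j\log\rho$, $\Pi$, $\eta_\xi$ and $q_\xi$, extended by zero at the vacuum, are continuous on every region of the form $\Sigma$. We can therefore pass to the limit in (1), (18) and (23), together with their initial values. This gives the Euler equations, the local energy inequality, and the entropy inequality for every $|\xi|<1$. ∎

## References

[BD] D. Bresch, B. Desjardins, Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, *Comm. Math. Phys.* 238 (2003).

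[CC] A. Córdoba, D. Córdoba, A pointwise estimate for fractionary derivatives with applications to partial differential equations, *Proc. Natl. Acad. Sci. USA* 100 (2003).

[CCS] K. Chueh, C. Conley, J. Smoller, Positively invariant regions for systems of nonlinear diffusion equations, *Indiana Univ. Math. J.* 26 (1977).

[CDNP] P. Constantin, T. Drivas, H. Nguyen, F. Pasqualotto, Compressible fluids and active potentials, *Ann. Inst. H. Poincaré C* 37 (2020).

[Ch] G.-Q. Chen, Convergence of the Lax–Friedrichs scheme for isentropic gas dynamics III, *Acta Math. Sci.* 6 (1986).

[CHLWW] G.-Q. Chen, F. Huang, T. Li, W. Wang, Y. Wang, Global finite-energy solutions of the compressible Euler–Poisson equations for general pressure laws with spherical symmetry, arXiv:2305.12615.

[CHW] G.-Q. Chen, F. Huang, T.-Y. Wang, Isothermal limit of entropy solutions of the Euler equations for isentropic gas dynamics, arXiv:2202.02235.

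[CKV] G. Chen, M.-J. Kang, A. Vasseur, From Navier–Stokes to BV solutions of the barotropic Euler equations, preprint (2024).

[CL1] G.-Q. Chen, P. LeFloch, Compressible Euler equations with general pressure law, *Arch. Ration. Mech. Anal.* 153 (2000).

[CL2] G.-Q. Chen, P. LeFloch, Existence theory for the isentropic Euler equations, *Arch. Ration. Mech. Anal.* 166 (2003).

[CP] G.-Q. Chen, M. Perepelitsa, Vanishing viscosity limit of the Navier–Stokes equations to the Euler equations for compressible fluid flow, *Comm. Pure Appl. Math.* 63 (2010); arXiv:0910.2360.

[DCL] X. Ding, G.-Q. Chen, P. Luo, Convergence of the Lax–Friedrichs scheme for isentropic gas dynamics I, II, *Acta Math. Sci.* 5 (1985).

[Di] R. DiPerna, Convergence of the viscosity method for isentropic gas dynamics, *Comm. Math. Phys.* 91 (1983).

[EEKO] S. Eo, N. Eun, M.-J. Kang, H. Oh, Stability of Riemann shocks for isothermal Euler by inviscid limits of global-in-time large Navier–Stokes flows, arXiv:2505.15078.

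[Ho] D. Hoff, Global solutions of the equations of one-dimensional, compressible flow with large data and forces, and with differing end states, *Z. Angew. Math. Phys.* 49 (1998).

[HW] F. Huang, Z. Wang, Convergence of viscosity solutions for isothermal gas dynamics, *SIAM J. Math. Anal.* 34 (2002).

[Ka] Ya. Kanel', On a model system of equations of one-dimensional gas motion, *Differ. Uravn.* 4 (1968).

[KS] A. Kazhikhov, V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, *J. Appl. Math. Mech.* 41 (1977).

[LPS] P.-L. Lions, B. Perthame, P. Souganidis, Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates, *Comm. Pure Appl. Math.* 49 (1996).

[LPT] P.-L. Lions, B. Perthame, E. Tadmor, Kinetic formulation of the isentropic gas dynamics and p-systems, *Comm. Math. Phys.* 163 (1994).

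[LS] P. LeFloch, V. Shelukhin, Symmetries and global solvability of the isothermal gas dynamics equations, *Arch. Ration. Mech. Anal.* 175 (2005).

[Mu] F. Murat, L'injection du cône positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$, *J. Math. Pures Appl.* 60 (1981).

[SS1] M. Schrecker, S. Schulz, Vanishing viscosity limit of the compressible Navier–Stokes equations with general pressure law, arXiv:1810.07636.

[SS2] M. Schrecker, S. Schulz, Inviscid limit of the compressible Navier–Stokes equations for asymptotically isothermal gases, arXiv:1911.07948.
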